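\documentclass[letterpaper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{microtype}
\usepackage{lmodern}
\usepackage{enumitem}
\usepackage{float}
\floatstyle{ruled}
\newfloat{algorithm}{htbp}{loa}
\floatname{algorithm}{Algorithm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\vol}{vol}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\calF}{\mathcal F}
\allowdisplaybreaks

\title{Linear-Size Spectral Sparsification without Logarithmic Overhead}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We compute a $(1\pm\eps)$-spectral sparsifier with $O(n/\eps^2)$ edges
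for any weighted undirected graph with $n$ vertices and $m$ edges. For
every fixed $\alpha>0$, the expected time on a word RAM is
\[
 O\!\left(n+\eps^{-2-\alpha}\,m\,(\log\log n)^{O(1)}\right).
\]
For constant $\eps$ this is optimal up to a power of $\log\log n$,
whereas earlier constructions lose a power of $\log n$. The edge weights
perform a random walk, and an edge pauses whenever its low moments in the
current error matrix are large. These moments cannot measure the norm of
the error. They do ensure that every moving edge has little overlap with
the large eigenvalues, and we show that random steps on such edges barely
raise the norm. After a decomposition of the graph, the moments become
local quantities with few bits. No Laplacian solver is then needed, and
all random probes can be evaluated together by word operations. Locality
also yields, for constant $\eps$, a fully dynamic sparsifier with $O(n)$
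edges and amortized update time $\exp((\log\log n)^{O(1)})$ against an
oblivious adversary.
\end{abstract}

\section{Introduction}\label{sec:introduction}

Write $L_G$ for the Laplacian of an undirected graph $G$ with positive
edge weights, so that a vertex function $f$ has energy
\[
 f^\top L_Gf=\sum_{e=uv}w_e\bigl(f(u)-f(v)\bigr)^2 .
\]
Batson, Spielman, and Srivastava~\cite{BSS} proved that $O(n/\eps^2)$
reweighted edges reproduce all these energies within a factor $1\pm\eps$.
We show that such edges can be found almost as fast as the graph can be
read.

\begin{theorem}\label{thm:main}
Fix $0<\alpha\le1$. Given $0<\eps<1$ and a weighted undirected graph $G$
with $n$ vertices and $m$ edges, a randomized algorithm returns a
reweighted subgraph $\widetilde G$ with $O(n/\eps^2)$ edges that, with
high probability, satisfies
$(1-\eps)L_G\preceq L_{\widetilde G}\preceq(1+\eps)L_G$.
Its expected running time on a word RAM is
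\[
 O\!\left(n+\eps^{-2-\alpha}\,m\,(\log\log n)^{O(1)}\right).
\]
\end{theorem}

The construction can be repaired locally when the graph changes.

\begin{theorem}\label{thm:dynamic}
Fix $0<\eps<1$. Suppose a graph on $n$ vertices starts empty and undergoes
polynomially many edge insertions and deletions, chosen by an oblivious
adversary, with weights in $[1,n^{O(1)}]$. After $n\log^{O(1)}n$ time for
initialization, we can maintain a reweighted subgraph in expected
amortized time $\exp((\log\log n)^{O(1)})$ per update. With high
probability it is at all times a $(1\pm\eps)$-spectral sparsifier with
$O(n/\eps^2)$ edges.
\end{theorem}

The overview below takes $\eps$ to be constant.

\paragraph{Where the logarithms come from.}
We start from the partial-coloring framework of Reis and
Rothvoss~\cite{RR}, in the form used by Vaughn~\cite{Vaughn}. A phase on
$p$ edges multiplies each weight by $1+x_e$, where $x\in[-1,1]^p$ has a
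constant fraction of its entries equal to $-1$. In coordinates where the
Laplacian is the identity, edge $e$ is a vector $a_e$, and the error of
the phase is the norm of $H=\sum_ex_ea_ea_e^\top$. Most of these vectors
have squared length at most $\delta=O(n/p)$, and error $O(\sqrt\delta)$
suffices.

Three logarithmic costs stand in the way. A trace power sees $\|H\|$ only
when its order is about $\log n$. Estimating a score for every edge, with
no mistakes, takes about $\log n$ random probes. Finally, the change of
coordinates needs an approximate inverse of the Laplacian that is valid on
all vectors at once, and such inverses are themselves built from
sparsifiers.

\paragraph{Watching only low moments.}
Let $x$ take independent random steps of size $\eta$, and let $\theta$ be
a large constant times $\sqrt\delta$. An edge moves only if
$\sum_{1\le k\le\ell}\|(H/\theta)^ka_e\|^2=O(\delta)$, where
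$\ell=O(\log\log n)$. A potential function shows that most edges pass this
test. An edge that passes has a very short projection onto the
eigenvectors of $H$ with eigenvalues well above $\theta$ in absolute
value: a $4^{-\ell}$ fraction of $\delta$ in squared length, which is an
inverse power of $\log n$.

This is enough to control the norm. On the span of those eigenvectors a
random step is negligible. Its block between that span and the rest has
norm $O(\eta\sqrt\delta)$, with no logarithm, by an inequality of
Bandeira, Boedihardjo, and van Handel~\cite{BBvH}. Such a block raises an
eigenvalue far above the threshold only to second order, by
$O(\eta^2\delta/\theta)$. The $O(\eta^{-2})$ steps of the walk therefore
add $O(\sqrt\delta)$ in total.

\paragraph{Replacing the solver.}
The same inequality lets the algorithm ignore any part of $a_e$ whose
squared length is at most $\delta/\log^3n$. We arrange that the remaining
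part is computed by $(\log\log n)^{O(1)}$ steps of diffusion on the graph.
Large bottlenecks are removed by an expander decomposition of a contracted
sample, which is small enough to absorb its own logarithmic cost. Small
sets that trap the diffusion are found by random exploration. If they hold
many edges, we color those edges. If they hold few, we lower the weights
around them so that the diffusion avoids them.

\paragraph{Running the probes together.}
A probe is now a short sequence of sparse matrix products on numbers with
$(\log\log n)^{O(1)}$ bits. All $O(\log n)$ probes run the same Boolean
circuit, so a constant number of word operations evaluates one gate for
all of them. This is our only use of parallelism within a word. Without
it, the time in Theorem~\ref{thm:main} grows by one factor of $\log n$.

\paragraph{Comparison with prior work.}
Sampling by effective resistance~\cite{SS} gives $O(n\log n/\eps^2)$
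edges. Lee and Sun~\cite{LS} first reached the size of~\cite{BSS} in
nearly linear time, and Jambulapati, Reis, and Tian~\cite{JRT} did so by
partial coloring. The closest result is Vaughn's~\cite{Vaughn}, with
worst-case time
$O(n+\eps^{-3}[m\log^2n+n\log^3n\,(\log\log n)^4])$. A preliminary
sparsification by the method of Koutis, Levin, and Peng~\cite{KLP} makes
these algorithms linear once the average degree is a large power of
$\log n$. Theorem~\ref{thm:main} covers every density, and gives
sparsification the overhead that Jambulapati and Sidford~\cite{JS}
achieved for solving one Laplacian system. Our bound is in expectation,
and the exponent of $\log\log n$ is large. We do not obtain time $O(m)$.
The dynamic sparsifiers of Abraham et al.~\cite{ADKKP} have
polylogarithmic update time and $n\log^{O(1)}n$ edges. We know of no
earlier dynamic sparsifier of linear size with update time $n^{o(1)}$.

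Several ingredients are borrowed. Coloring by a random walk is due to
Bansal~\cite{Bansal} and to Lovett and Meka~\cite{LM}. Our test is a
truncated, parallel form of Vaughn's rule for accepting or skipping a
random sign according to a barrier score. The inequality of~\cite{BBvH}
was used for discrepancy in~\cite{BJM} and for Eulerian sparsification
in~\cite{JSSTZ}. Bilu and Linial~\cite{BL} observed that the obstructions
to a random signing have logarithmic size. Exploring from random seeds at
random scales follows Spielman and Teng~\cite{ST}, and the link between
small nonexpanding sets and the number of small eigenvalues is that of
Arora, Barak, and Steurer~\cite{ABS}. Applying an expander decomposition
only to a much smaller graph is an idea of~\cite{JS}.

\section{Preliminaries}\label{sec:preliminaries}

The symbol $\|\cdot\|$ denotes the Euclidean or operator norm, and
$\|\cdot\|_F$ the Frobenius norm. For an arbitrarily oriented edge $e=uv$,
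put $\nabla_ef=b_e^\top f=f(u)-f(v)$. The degree $d_v$ counts edge ends at
$v$, and $\vol(X)=\sum_{v\in X}d_v$. The input graph is simple, while
intermediate graphs may have parallel edges. The letter $n$ always denotes
the number of input vertices, which we may assume is large. High
probability means $1-n^{-c}$ for any fixed $c$. Constants may depend on
$c$ and $\alpha$.

A word has $\Omega(\log n)$ bits. Arithmetic, bitwise operations, and
drawing a random word take constant time, so $p$ words can be sorted in
$O(p\log\log p)$ time~\cite{Han}. A weight is a floating-point number
stored in $O(1)$ words. Theorem~\ref{thm:main} needs no other bound on
the weights.

\paragraph{Gaussian domination.}
Let $g$ be a standard Gaussian vector in $\R^p$. Call a random vector $x$
\emph{dominated} if $\E\Psi(x)\le\E\Psi(3g)$ for every convex $\Psi\ge0$.

\begin{lemma}\label{lem:dominated}
Let $x=\eta\sum_{t<T}J_t\sigma_t$ with $\eta^2T\le4$, where each
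$\sigma_t$ is a fresh uniform sign vector and $J_t$ is a diagonal $0/1$
matrix chosen before $\sigma_t$ is drawn. Then $x$ is dominated.
\end{lemma}

\begin{proof}
For fixed $J$, the vector $J\sigma$ is distributed as the conditional
expectation of $\sqrt{\pi/2}\,g$ given the signs of $g$ on the support of
$J$. By Jensen's inequality,
$\E\Psi(y+\eta J\sigma)\le\E\Psi(y+\eta\sqrt{\pi/2}\,g)$. The right side is
convex in $y$, so we may replace the steps one at a time, from last to
first. The result is Gaussian with variance at most $2\pi<9$ in each
coordinate. Adding independent centered noise can only increase $\E\Psi$.
\end{proof}

\begin{lemma}\label{lem:cross}
Let $a_i,b_i\in\R^N$ with $N\le n^3$. Suppose
$\sum_ia_ia_i^\top\preceq I$, $\sum_ib_ib_i^\top\preceq I$,
$\|a_i\|^2\le\delta$, and $\|b_i\|^2\le\delta/\log^3n$. If $x$ is
dominated, then $\|\sum_ix_ia_ib_i^\top\|=O(\sqrt\delta)$ with high
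probability.
\end{lemma}

\begin{proof}
For symmetric $d\times d$ matrices $A_i$, put $\sigma^2=\|\sum_iA_i^2\|$,
and let $v^2$ be the norm of the matrix with entries $\Tr A_iA_j$.
Bandeira, Boedihardjo, and van Handel~\cite{BBvH} prove
\[
 \E\Bigl\|\sum_ig_iA_i\Bigr\|\le2\sigma+O\bigl(\sqrt{v\sigma}\,\log^{3/4}d\bigr).
\]
Take $A_i=\bigl(\begin{smallmatrix}0&a_ib_i^\top\\
b_ia_i^\top&0\end{smallmatrix}\bigr)$, so that $\sigma^2\le\delta$ and
$\Tr A_iA_j=2\langle a_i,a_j\rangle\langle b_i,b_j\rangle$. The entrywise
product of two positive semidefinite matrices has norm at most the norm of
the first times the largest diagonal entry of the second. Hence
$v^2\le2\delta/\log^3n$, and $\varphi(y)=\|\sum_iy_iA_i\|$ has Gaussian
mean $O(\sqrt\delta)$. The function $\varphi$ is convex and $v$-Lipschitz.
Domination and Gaussian concentration give
$\E e^{\lambda\varphi(x)}\le\exp(3\lambda\E\varphi(g)+9\lambda^2v^2/2)$
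for $\lambda\ge0$. Thus $\varphi(x)\le3\E\varphi(g)+\sqrt\delta$ except
with probability $\exp(-\Omega(\log^3n))$.
\end{proof}

\paragraph{Estimating row norms.}
The next lemma is the standard technique of bit slicing, applied to a
random projection.

\begin{lemma}\label{lem:packing}
Suppose a matrix $M$ is applied by $Z\le n^{O(1)}$ additions and
multiplications by constants, and has at most $Z$ rows and columns.
Suppose that on every sign vector all constants and intermediate values
are fixed-point numbers with $b\ge\log\log n$ bits. In time $O(Zb^2)$ we
can estimate all squared row norms of $M$ within a factor of two, with
high probability.
\end{lemma}

\begin{proof}
For $k=O(\log n)$ independent uniform sign vectors $\xi_j$, the averages
$k^{-1}\sum_j(M\xi_j)_i^2$ are such estimates~\cite{Achlioptas}. The
squares $(M\xi)_i^2$ are computed by a Boolean circuit with $O(Zb^2)$
gates. Store the $k$ values of each wire as one string of $k$ bits. A gate
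then costs $O(1)$ word operations. To sum over $j$, count the ones on each
output wire in $O(\log k)$ operations.
\end{proof}

\paragraph{Expanders.}
An unweighted multigraph is a \emph{$\phi$-expander} if at least
$\phi\vol(X)$ edges leave every set $X$ with at most half the volume.
Cheeger's inequality then gives
\begin{equation}\label{eq:cheeger}
 \min_{c\in\R}\sum_vd_v(f(v)-c)^2\le\frac2{\phi^2}\sum_e(\nabla_ef)^2 .
\end{equation}

\begin{fact}[Saranurak and Wang~\cite{SW}]\label{fact:sw}
Consider a multigraph with $q\ge2$ edges, and let $0<\phi<1$.
\begin{enumerate}[label=\textup{(\alph*)},itemsep=1pt,topsep=3pt]
\item In time $O(\phi^{-1}q\log^4q)$ one can find a vertex partition
that, except with probability $q^{-c}$ for any fixed $c$, cuts
$O(\phi q\log^3q)$ edges and has parts inducing $\phi$-expanders.
\item If the graph is a $\phi$-expander and $k\le\phi q/10$ edges are
deleted online, one can deterministically maintain a growing vertex set of
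volume at most $8k/\phi$ whose complement induces a $\phi/6$-expander.
The total time is $O(\phi^{-2}k\log q)$.
\end{enumerate}
\end{fact}

\section{Finding a partial coloring from low moments}\label{sec:coloring}

In this section the vectors are arbitrary. Write
$H(x)=\sum_ix_iu_iu_i^\top$.

\begin{theorem}[Partial coloring]\label{thm:partial}
Let $u_1,\ldots,u_p\in\R^N$ with $p,N\le n^3$. Suppose
$\sum_iu_iu_i^\top\preceq I$ and $\|u_i\|^2\le\delta$, where
$1/n\le\delta\le1$. For some $\ell=O(\log(\delta^{-1}\log n))$,
Algorithm~\ref{alg:walk} takes $O(\ell^6/\delta)$ steps and returns a
dominated vector $x\in[-1,1]^p$ such that
\begin{enumerate}[label=\textup{(\roman*)},itemsep=1pt,topsep=3pt]
\item with probability at least $1/3$, at least $p/4$ entries of $x$ are
$\pm1$;
\item with high probability, $\|H(x)\|=O(\sqrt\delta)$.
\end{enumerate}
A step uses the vectors only through estimates of $\|H(x)^ku_i\|^2$ for
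$k\le\ell$, which must be correct within a factor of two with high
probability.
\end{theorem}

\paragraph{The walk.}
Let $\theta$ be the least power of two that is at least $32\sqrt\delta$,
and $\eta$ the greatest power of two that is at most $\sqrt\delta/\ell^3$.
Choose the constant in $\ell$ so that
\begin{equation}\label{eq:ell}
 4^{\ell-1}\ge\eta^{-2}\log^3n .
\end{equation}
Set
\[
 T=4/\eta^2,\qquad \beta_t=1-\frac t{2T},\qquad
 F(\lambda)=\sum_{k=1}^\ell\lambda^{2k}.
\]

\begin{algorithm}[htbp]
\caption{\textsc{PausedWalk}$(u_1,\ldots,u_p;\delta)$}\label{alg:walk}
\begin{enumerate}[leftmargin=2.4em,itemsep=2pt,topsep=3pt]
\item Start from $x_0=0$.
\item Repeat for $t=0,\ldots,T-1$.
\begin{enumerate}[label=(\alph*),leftmargin=2em,itemsep=2pt,topsep=2pt]
\item With $Y_t=\beta_{t+1}H(x_t)/\theta$, estimate each score
$u_i^\top F(Y_t)u_i=\sum_{k=1}^\ell\|Y_t^ku_i\|^2$.
\item Let $M_t$ contain the $i$ with $|x_{t,i}|<1$ whose estimate is at
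most $2\delta$.
\item Obtain $x_{t+1}$ by adding $\eta\sigma_i$ to each coordinate
$i\in M_t$, with fresh uniform signs $\sigma_i$.
\end{enumerate}
\item Return $x_T$.
\end{enumerate}
\end{algorithm}

All coordinates are multiples of $\eta$, so they never pass $\pm1$. The
output is dominated by Lemma~\ref{lem:dominated}. In the rest of the proof
we replace any wrong estimate by the exact score, which changes the run
only with probability $n^{-c}$. A moving index then has score at most
$4\delta$. An index that pauses strictly inside $[-1,1]$ has score above
$\delta$.

\paragraph{A trace inequality.}
For symmetric $Y,E$, an integer $r\ge2$, and integers $a_j\ge0$ with sum
$a$,
\begin{equation}\label{eq:trace}
 \bigl|\Tr(Y^{a_1}EY^{a_2}E\cdots Y^{a_r}E)\bigr|
 \le\|E\|^{r-2}\Tr(|Y|^aE^2).
\end{equation}
By continuity assume that $Y$ is invertible, and replace $Y^{a_j}$ by
$\sgn(Y)^{a_j}|Y|^{z_j}$ with complex $z_j$. By the three-lines theorem,
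the supremum of the absolute trace over the imaginary parts is log-convex
in the real parts. We may therefore take the real parts to be
$(a,0,\ldots,0)$, up to a cyclic shift. The trace then has the form
$\Tr(V|Y|^{a/2}E\,R\,E|Y|^{a/2})$ with $V$ unitary and
$\|R\|\le\|E\|^{r-2}$. This is at most $\|R\|\,\|E|Y|^{a/2}\|_F^2$ in
absolute value.

\paragraph{Few indices pause.}
Put $X_t=\beta_tH(x_t)/\theta$. Condition on the past and on $M_t$, and
write $Y=Y_t$. Since $X_t=(1+\kappa)Y$ with $\kappa\ge\eta^2/8$, the
convexity of $F$ gives
\begin{equation}\label{eq:shrink}
 \Tr F(Y)\le\Tr F(X_t)-\frac{\eta^2}8\Tr\bigl(YF'(Y)\bigr).
\end{equation}
Next, $X_{t+1}=Y+E$ with $E=\zeta\sum_{i\in M_t}\sigma_iu_iu_i^\top$ and
$\|E\|\le\zeta\le\eta/\theta\le1/(32\ell^3)$. Expand $\Tr F(Y+E)$ into
words in $Y$ and $E$. Words with one factor $E$ have mean zero.

To bound the others, put $m_a(i)=u_i^\top|Y|^au_i$. An odd power of
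$|\lambda|$ is at most the average of the two adjacent even powers. Hence,
for $i\in M_t$,
\begin{align*}
 \sum_{a=0}^{2\ell-2}m_a(i)&\le2u_i^\top(I+F(Y))u_i\le10\delta,&
 \sum_{a=0}^{2\ell-2}(a+1)m_a(i)&\le2\delta+3u_i^\top YF'(Y)u_i .
\end{align*}
The words with two factors $E$ contribute, in expectation, at most
\begin{align*}
 \zeta^2\sum_{i\in M_t}\sum_{k=1}^\ell k\sum_{a+b=2k-2}m_a(i)m_b(i)
 &\le\zeta^2\sum_{i\in M_t}\ \sum_{a,b\le2\ell-2}(b+1)m_a(i)m_b(i)\\
 &\le10\delta\zeta^2\bigl(2p\delta+3\Tr(YF'(Y))\bigr).
\end{align*}
Here we used $2k=(a+1)+(b+1)$ and the symmetry between $a$ and $b$.

At most $(2\ell)^r$ words have $r$ factors $E$ and a given number of
factors $Y$, and $\sum_{r\ge3}(2\ell)^r\zeta^{r-2}\le1$. Moreover
$\E E^2\preceq\zeta^2\delta\sum_{i\in M_t}u_iu_i^\top$. By
\eqref{eq:trace}, the words with $r\ge3$ contribute at most
$\zeta^2\delta\sum_{i\in M_t}\sum_am_a(i)\le10\zeta^2\delta^2p$.

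Since $30\delta\zeta^2\le\eta^2/32$, the negative term in
\eqref{eq:shrink} absorbs the multiple of $\Tr(YF'(Y))$. We are left with
\[
 \E\Tr F(X_{t+1})\le\E\Tr F(X_t)+\eta^2p\delta/32 .
\]
Thus $\E\Tr F(Y_t)\le\E\Tr F(X_t)\le p\delta/8$ for all $t<T$. The scores
sum to at most $\Tr F(Y_t)$, so in expectation at most $p/8$ of them
exceed $\delta$.

Let $\nu$ count the entries of $x_T$ that are not $\pm1$. These indices
were eligible to move at every step, so $\E|M_t|\ge\E\nu-p/8$. Therefore
\[
 p\ge\E\|x_T\|^2=\eta^2\sum_{t<T}\E|M_t|\ge4(\E\nu-p/8).
\]
So $\E\nu\le3p/8$, and $\nu\le3p/4$ with probability at least $1/2$.
Allowing for wrong estimates gives (i).

\paragraph{Large eigenvalues grow slowly.}
Condition again on the past and on $M_t$. Write $H=H(x_t)$ and
$H(x_{t+1})=H+\eta Z$, where $Z=\sum_{i\in M_t}\sigma_iu_iu_i^\top$ has
norm at most one. Let $Q$ project onto the eigenvectors of $H$ whose
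eigenvalues exceed $4\theta$ in absolute value. The corresponding
eigenvalues of $Y_t$ exceed $2$ in absolute value, so
$F(Y_t)\succeq4^\ell Q$. By \eqref{eq:ell}, every moving index has
\[
 \|Qu_i\|^2\le4^{1-\ell}\delta\le\eta^2\delta/\log^3n .
\]
Apply Lemma~\ref{lem:cross} to the pairs $(u_i,Qu_i)$, and then to the
pairs $(Qu_i,Qu_i)$ with $\eta^2\delta$ in place of $\delta$. With high
probability,
\[
 \|ZQ\|=O(\sqrt\delta),\qquad \|QZQ\|=O(\eta\sqrt\delta).
\]
Put $\mu_t=\max\{\|H\|,6\theta\}$. For a unit vector $z$, let
$r=\|z-Qz\|$. Splitting $z$ along $Q$ and using $\eta\le\theta$ gives
\begin{align*}
 |z^\top(H+\eta Z)z|
 &\le\mu_t(1-r^2)+5\theta r^2+2\eta\|ZQ\|\,r+\eta\|QZQ\|\\
 &\le\mu_t-\theta r^2+2\eta\|ZQ\|\,r+\eta\|QZQ\|\\
 &\le\mu_t+\eta^2\|ZQ\|^2/\theta+\eta\|QZQ\| .
\end{align*}
Hence $\mu_{t+1}\le\mu_t+O(\eta^2\sqrt\delta)$. A union bound over the
$4/\eta^2$ steps gives $\mu_T=O(\sqrt\delta)$. This proves (ii) and
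completes the proof of Theorem~\ref{thm:partial}.

\section{Normalizing a graph locally}\label{sec:normalizing}

We now prepare a graph with $p$ edges for Theorem~\ref{thm:partial}. Let
$\Delta$ be a power of four with $4\le\Delta\le p/n$. The error we aim for
is $O(\Delta^{-1/2})$. Put $\Lambda=\log(\Delta\log n)$.

\subsection{Bounding weights and degrees}\label{sec:bands}

\begin{lemma}\label{lem:bands}
Let $G$ have at most $n$ vertices and $p$ edges. In time $p\Lambda^{O(1)}$
we can build a multigraph $G^*$ on the same edge set, possibly with loops,
such that
\begin{enumerate}[label=\textup{(\roman*)},itemsep=1pt,topsep=3pt]
\item all degrees are at most $\Delta$, and $O(p/\Delta)$ vertices meet an
edge that is not a loop;
\item the weights $w_e^*$ lie in $[1/B,1]$ with $B\le16\Delta^{\alpha/8}$,
and each $\sqrt{w_e^*}$ has $O(\log\Delta)$ bits;
\item for every vertex function $f$ on $G$ there is a vertex function
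$f^*$ on $G^*$ with
\[
 \sum_e\bigl(\sqrt{w_e}\,\nabla_ef-\sqrt{w_e^*}\,\nabla_ef^*\bigr)^2
 =O(1/\Delta)\,f^\top L_Gf .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Say that $e$ has class $j$ if $16^{-j}\le w_e<16^{1-j}$. Run Kruskal's
algorithm in order of increasing class to get a spanning forest $\calF$.
Root it and number the vertices in preorder.

We form clusters level by level, starting from single vertices. At level
$j$, the edges of $\calF$ of class at most $j$ that join different
clusters form a forest on the clusters. Partition its nonisolated nodes
into stars with at least two nodes, and merge each star. This absorbs at
least half of these edges. If we skip the levels with no such edge, the
total work is $O(n)$ union--find operations.

Let $i(e)$ be the level at which $e\in\calF$ is absorbed, so
$w_e\ge16^{-i(e)}$. By induction, a path of $\calF$ inside a level-$J$
cluster has at most $2\cdot3^{J-i}$ edges with $i(e)=i$. Hence
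$\sum_e6^{i(e)-J}\le4$ along the path. If its ends are $u$ and $v$,
Cauchy--Schwarz gives
\begin{equation}\label{eq:path}
 (f(u)-f(v))^2\le4\cdot16^J\sum_{e\text{ on the path}}
       (3/8)^{J-i(e)}\,w_e(\nabla_ef)^2 .
\end{equation}

Set $b=\lceil\frac\alpha8\log_{16}\Delta\rceil$, $B=16^b$, and
$r=\lceil2\log_{16}\Delta\rceil$. Band $a$ consists of the classes
$ab+1,\ldots,ab+b$, and it uses the clusters of level $J_a=ab-r$. In each
such cluster, list the ends of band-$a$ edges in preorder. Cut the list
into blocks of $\Delta$ ends, allowing the last block to be shorter. The
blocks of all bands are the vertices of $G^*$, and an edge joins the
blocks containing its two ends. For $e$ in band $a$, obtain
$\sqrt{w_e^*}$ by rounding $4^{ab}\sqrt{w_e}$ up to a multiple of
$1/(B\Delta)$. This gives (ii), and the rounding has relative size at most
$1/\Delta$. Sorting and union--find fit within the stated time.

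On a block of band $a$, let $f^*$ be $4^{-ab}$ times the value of $f$ at
the first end in the block. Apart from rounding, we must bound the cost of
moving every end to the first end of its block. A subtree is an interval
in preorder, so an edge of $\calF$ separates the ends of at most two
blocks in each band. Weights in band $a$ are below $16^{-ab}$. By
\eqref{eq:path}, the sum of the weighted squared displacements is at most
\[
 \sum_{e\in\calF}w_e(\nabla_ef)^2
   \sum_{a:\,J_a\ge i(e)}8\Delta\,16^{-r}(3/8)^{J_a-i(e)}
 \le\frac{13}\Delta\,f^\top L_Gf .
\]
This proves (iii).

Clusters split into several blocks account for at most $4p/\Delta$ blocks.
Suppose a cluster has a single block in band $a$, and that block meets an
edge that is not a loop. Then an edge of class at most $J_a+r+b$ leaves
the cluster. By Kruskal's rule, so does an edge of $\calF$ of at most that
class. The cluster is therefore merged at a level in $(J_a,J_a+r+b]$. For
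a given cluster this happens in at most $2+r/b=O(1)$ bands. There are at
most $2n\le2p/\Delta$ distinct clusters, which proves (i).
\end{proof}

\subsection{Removing large bottlenecks}\label{sec:bottlenecks}

In the rest of this section, $G$ is a multigraph with no loops or isolated
vertices, with $n\le p\le n^2$ edges and degrees at most $\Delta$. Its
weights are as in Lemma~\ref{lem:bands}(ii).

\begin{lemma}\label{lem:poincare}
There is a power of four $\gamma<1$ with $1/\gamma=(\Delta\log n)^{O(1)}$
for which the following holds. In time $O(p)$ we can partition the
vertices so that, with high probability, at least $p/2$ edges lie inside
parts, and every vertex function can be shifted by a constant on each part
to satisfy
\begin{equation}\label{eq:poincare}
 \gamma\|f\|^2\le\sum_{e\text{ inside a part}}w_e(\nabla_ef)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Put $\kappa=\log^{20}n$. A component with fewer than $\kappa$ vertices is
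one \emph{cell}. Cut a spanning tree of every other component into
connected cells with between $\kappa$ and $2\kappa\Delta$ vertices. Sample
each edge independently with probability $q=\log^{-10}n$, and contract the
cells in the sample. If fewer than $qp/4$ sampled edges join different
cells, take the cells as parts. Otherwise apply Fact~\ref{fact:sw}(a) to
those edges with $\phi=\log^{-4}n$, and let each part be the union of the
cells in one expander. With high probability the sample has at most $2qp$
edges, the time is $O(p)$, and fewer than $qp/4$ sampled edges are cut. We
abort if the time bound is exceeded.

Expanders are connected, so the partition arises by merging cells along at
most $2p/\kappa$ edges of $G$. There are $\exp(O(p/\log^{19}n))$
partitions of this kind. A fixed one that cuts more than $p/2$ edges of
$G$ cuts at least $qp/4$ sampled edges, except with probability
$e^{-qp/16}$. A union bound gives the first claim.

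Now fix a part, and let $\mathcal E=\sum_e(\nabla_ef)^2$ over the edges
inside it. On each cell let $\bar f$ be the value of $f$ at one chosen
vertex of the cell. Following paths in the cells gives
$\sum_vd_v(f(v)-\bar f(v))^2\le4\kappa^2\Delta^3\mathcal E$. Hence
$\sum_e(\nabla_e\bar f)^2=O(\kappa^2\Delta^3\mathcal E)$ over the sampled
edges in the part. By \eqref{eq:cheeger}, some constant $c$ has
$\sum_v(\bar f(v)-c)^2=O(\phi^{-2}\kappa^3\Delta^4\mathcal E)$, and the
same bound follows for $f-c$. Since $w_e\ge1/B$, we can take
$1/\gamma=O(B\phi^{-2}\kappa^3\Delta^4)$.
\end{proof}

From now on $S=2^s$ is the least power of two with
\begin{equation}\label{eq:S}
 S^{1/4}\ge64\Delta^2\gamma^{-1}\log^3n .
\end{equation}
Thus $s=\Theta(\Lambda)$, and $s$ is large because $n$ is.

\subsection{Finding small traps}\label{sec:traps}

In this subsection we ignore the weights. Let $L$ be the unweighted
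Laplacian, $D=\diag(d_v)$, $P=I-D^{-1}L$ the transition matrix of the
random walk, and $W=D^{1/2}PD^{-1/2}$. Write $W_Y$ for the principal
submatrix on a vertex set $Y$.

\begin{lemma}\label{lem:traps}
In expected time $p\Delta s^{O(1)}$ we can find disjoint sets
$X_1,X_2,\ldots$ of at most $S^4$ vertices each, such that every
$v\in X_i$ has at least $d_v/16$ edges into $X_i$. With $X=\bigcup_iX_i$,
the inequality
\begin{equation}\label{eq:dirichlet}
 y^\top Ly\ge\frac1{2s^2}\,y^\top Dy
\end{equation}
holds on a subspace of the functions vanishing on $X$, whose expected
codimension among those functions is at most $p\Delta s^{O(1)}/S$.
\end{lemma}

\paragraph{The exploration.}
Put $\tau=s^2$, and make $128\tau s$ independent passes. In a pass, do the
following with probability $2^{-i}$, independently for each vertex $w$ and
each $i=0,\ldots,s$. Run $d_w2^is$ random walks of length $\tau$ from $w$,
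and call the set $N$ of visited vertices \emph{explored}. Remove from $N$
the vertices already in $X$. Then repeatedly peel off any vertex $v$ with
fewer than $d_v/16$ edges into what remains. A nonempty remainder becomes
the next set $X_j$.

Every explored set has at most $S^4$ vertices. The expected sum of their
volumes is $p\Delta s^{O(1)}$, which also bounds the expected time.

Let $Y$ be the set peeled from one explored set. Orient the edges inside
$Y$ in the order of peeling. Each $u$ has at most $d_u/16$ outgoing edges,
so for every $z$ supported on $Y$,
\[
 2\sum_{u\to v}|z_uz_v|\le\sum_{u\to v}\bigl(4z_u^2+z_v^2/4\bigr)
 \le\tfrac12z^\top Dz .
\]
Thus $\|W_Y\|\le1/2$.

\paragraph{Popular walks hit $X$.}
Give a walk $v_0,\ldots,v_k$ the mass $d_{v_0}\prod_jP(v_j,v_{j+1})$. This
measure is stationary and reversible, and its total is $2p$ for each $k$.
Call a walk of length $s$ a \emph{window}. For a window $\pi$ and a vertex
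$w$, put
\[
 \mu_w(\pi)=\min_{v\in\pi}\ \max_{0\le j\le\tau}P^j(v,w).
\]
The window is \emph{popular} if the values $\mu_w(\pi)$ that are at least
$1/S$ have sum at least $1/(32\tau)$.

Suppose $\mu_w(\pi)\ge1/S$, and let $i=\lceil\log_2(1/\mu_w(\pi))\rceil$.
By reversibility, a walk from $w$ visits any given vertex of $\pi$ with
probability at least $\mu_w(\pi)/d_w$. The exploration for $(w,i)$
therefore covers $\pi$ with probability at least $1-(s+1)e^{-s}\ge1/2$,
and it is performed with probability at least $\mu_w(\pi)/2$. Over all
seeds and passes, a popular window lies in no explored set with
probability at most $e^{-s}$.

A window that lies in an explored set $N$ and avoids $X$ lies in the set
$Y$ peeled from $N$. The windows inside $Y$ have total mass at most
$\|W_Y\|^s\vol(Y)\le\vol(N)/S$. Consequently
\begin{equation}\label{eq:popular}
 \E[\text{mass of the popular windows that avoid }X]\le p\Delta s^{O(1)}/S .
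\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:traps}]
Consider the walks $v_0,\ldots,v_\tau$ that avoid $X$, and write
$\pi_j=(v_j,\ldots,v_{j+s})$. A walk has type 1 if some $\pi_j$ is
popular. Otherwise it has type 2 if, for some $j\le\tau-s$,
\begin{equation}\label{eq:stall}
 \mu_{v_0}(\pi_j)\ge\max\bigl\{1/S,\ P^j(v_j,v_0)/2\bigr\}.
\end{equation}
The remaining walks have type 3. Let $A_k(u,v)$ be the mass of the walks
of type $k$ from $u$ to $v$, divided by $\sqrt{d_ud_v}$. If $\bar X$ is
the complement of $X$, then $W_{\bar X}^\tau=A_1+A_2+A_3$.

The entries of $A_1$ are at most one, so $\|A_1\|_F^2$ is at most the mass
of type 1. By stationarity and \eqref{eq:popular},
$\E\|A_1\|_F^2\le p\Delta s^{O(1)}/S$.

For type 2, condition the stationary walk on $v_j,\ldots,v_\tau$. Then
$v_0$ has distribution $P^j(v_j,\cdot)$. If $\pi_j$ is not popular,
\eqref{eq:stall} has conditional probability at most
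\[
 \sum_{w:\,\mu_w(\pi_j)\ge1/S}2\mu_w(\pi_j)\le\frac1{16\tau}.
\]
Summing over $j$, the mass of type 2 ending at $v$ is at most $d_v/16$.
The mass starting at $u$ is at most $d_u$. Cauchy--Schwarz gives
$\|A_2\|\le1/4$.

Along a walk of type 3, put $q_j=P^j(v_j,v_0)$, so $q_0=1$. Since
\eqref{eq:stall} fails, each $j\le\tau-s$ has an index $j'\in[j,j+s]$ with
$q_{j'}<\max\{1/S,q_j/2\}$. After at most $s$ such moves we reach an index
with $q_j<1/S$. Let $R_j$ keep the entries $W^j(u,v)$ with $P^j(v,u)<1/S$
and be zero elsewhere. Entrywise, $A_3\le\sum_{j=1}^\tau R_jW^{\tau-j}$.
Since $W^j(u,v)^2=P^j(u,v)P^j(v,u)$, we have $\|R_j\|_F^2\le2p/S$. Hence
$\|A_3\|_F^2\le2\tau^2p/S$.

It follows that $W_{\bar X}^\tau$ has at most $16\|A_1+A_3\|_F^2$ singular
values above $1/2$. Every eigenvalue of $W_{\bar X}$ above $1-1/(2\tau)$
produces one. Inequality \eqref{eq:dirichlet} holds whenever $D^{1/2}y$ is
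orthogonal to the corresponding eigenvectors.
\end{proof}

\subsection{Building the local operator}\label{sec:operator}

Put $K=Bs^{10}$ and $\gamma'=\gamma/(16\Delta)$. We will choose edge
weights $0\le\omega_e\le w_e$, a diagonal matrix
$0\preceq\Gamma\preceq\gamma I$, and a positive diagonal matrix $\Theta$.
Define a matrix $C$ with one column for each vertex. It has a row
$c_e^\top=\sqrt{\omega_e}\,b_e^\top\Theta^{-1/2}$ for each edge, followed
by the rows of $\Gamma^{1/2}\Theta^{-1/2}$. If $L_\omega$ is the Laplacian
with weights $\omega$, then
\[
 C^\top C=\Theta^{-1/2}(L_\omega+\Gamma)\Theta^{-1/2}.
\]

\begin{lemma}\label{lem:operator}
In expected time $p\Delta s^{O(1)}$ we can choose $\omega,\Gamma,\Theta$
so that the entries of $C$ have $O(s)$ bits, $C^\top C\preceq I$, and
$\Gamma\succeq\gamma'\Theta$. With probability at least $4/5$, at least
$p/128$ edges satisfy
\begin{equation}\label{eq:good}
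 \omega_e=w_e,\qquad \|(I-C^\top C)^Kc_e\|^2\le S^{-1/4}.
\end{equation}
\end{lemma}

\begin{proof}
Once $\omega$ is chosen, let $\Theta_{vv}$ be the least power of four that
is at least $2((L_\omega)_{vv}+\gamma)$. Then $C^\top C\preceq I$ and
$\Theta\preceq16\Delta I$. We will take $\Gamma$ to be either
$\gamma'\Theta$ or $\gamma I$. Both choices satisfy
$\gamma'\Theta\preceq\Gamma\preceq\gamma I$.

Apply Lemma~\ref{lem:traps}. If $\vol(X)\le p/s^6$, stop. Otherwise save
the subgraphs induced by the $X_i$, and delete $X$ and any vertices that
become isolated. Repeat while at least $p/2$ edges remain. There are at
most $s^6+1$ rounds. By \eqref{eq:S}, Markov's inequality, and a union
bound, with probability at least $9/10$ every codimension in
Lemma~\ref{lem:traps} is at most $p/\sqrt S$.

\medskip\noindent\emph{Case 1: fewer than $p/2$ edges remain.}
A round deletes at most $\vol(X)$ edges and saves at least $\vol(X)/32$,
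so the saved subgraphs hold at least $p/64$ edges. Each has at most $S^5$
edges. Apply Fact~\ref{fact:sw}(a) to each one, with $\phi=s^{-4}$ and
failure probability at most $1/100$. This takes time $ps^{O(1)}$ in total,
and a successful call cuts an $O(1/s)$ fraction of its edges. By Markov's
inequality, with probability at least $9/10$ the successful calls leave at
least $p/128$ edges inside expanders.

Set $\omega_e=w_e$ on all uncut saved edges and $\omega_e=0$ elsewhere,
and take $\Gamma=\gamma'\Theta$. Consider the block of
$\Theta^{-1/2}L_\omega\Theta^{-1/2}$ belonging to one expander. There
$\Theta_{vv}$ is at most $16$ times the degree in the expander. By
\eqref{eq:cheeger}, the nonzero eigenvalues of the block are at least
$\phi^2/(32B)$. For an edge $e$ of the expander, $c_e$ lies in the image
of the block and has norm at most one. The squared norm in \eqref{eq:good}
is therefore at most $\exp(-K\phi^2/(16B))=e^{-s^2/16}\le S^{-1/4}$.

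\medskip\noindent\emph{Case 2: the last round has $\vol(X)\le p/s^6$.}
Work in the graph of that round, which has at least $p/2$ edges, and let
$L,D,P$ refer to it. All other edges get $\omega_e=0$. We do not delete
$X$, since that could create new traps. Instead we use a ground-state
(Doob) transform.

Let $\psi_j(v)$ be the probability that the walk from $v$ visits $X$ by
time $j$. Put $\psi=s^{-4}\sum_{j<s^4}\psi_j$ and $h=4^{-s\psi}$. We have
$\psi=1$ on $X$, so $h=S^{-2}$ there. Since $P\psi_j\le\psi_{j+1}$, we get
$P\psi\le\psi+s^{-4}$. Jensen's inequality now gives $Ph\ge(1-2s^{-3})h$,
that is,
\begin{equation}\label{eq:subsolution}
 (Lh)_v\le2s^{-3}d_vh_v\qquad\text{for all }v .
\end{equation}
By stationarity, $\sum_vd_v\psi(v)\le s^4\vol(X)\le p/s^2$. Thus all but
$p/s$ edges have $\psi<1/s$ at both ends.

Running the recurrence for $\psi_j$ with $O(s)$ bits and rounding down, we
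compute integers $j_v\ge0$ with $s\psi(v)-2\le j_v\le s\psi(v)$. Set
$\omega_e=4^{-j_u-j_v}w_e$ for $e=uv$, and take $\Gamma=\gamma I$. Then
$\omega_e=w_e$ on all but $p/s$ edges, and
\begin{equation}\label{eq:omega}
 h_uh_v/B\le\omega_e\le256\,h_uh_v .
\end{equation}

Let $L_h$ be the Laplacian with weights $h_uh_v$. Given $z$, put
$y_v=h_vz_v$. Sum the identity
\[
 (y_u-y_v)^2=h_uh_v(z_u-z_v)^2+(h_u-h_v)(h_uz_u^2-h_vz_v^2)
\]
over the edges and use \eqref{eq:subsolution} to obtain
\[
 y^\top Ly=z^\top L_hz+\sum_vh_vz_v^2(Lh)_v
 \le z^\top L_hz+2s^{-3}y^\top Dy .
\]
Write $y=y'+y''$, where $y'$ vanishes on $X$ and $y''$ is supported on
$X$. Since $\Delta S^{-4}\le\gamma$, we have
$(y'')^\top Dy''\le\gamma\|z\|^2$. For $z$ in a subspace of codimension at
most $p/\sqrt S$, inequality \eqref{eq:dirichlet} applies to $y'$. Also
$(y')^\top Ly'\le2y^\top Ly+4(y'')^\top Dy''$. Together these give
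\[
 \frac{y^\top Dy}{2s^2}\le2y^\top Ly+5(y'')^\top Dy''
 \le2z^\top L_hz+\frac{4y^\top Dy}{s^3}+5\gamma\|z\|^2 .
\]
As $s\ge16$, it follows that $y^\top Dy\le20s^2z^\top(L_h+\gamma I)z$. The
inequality $h_uh_v(z_u^2+z_v^2)\le h_uh_v(z_u-z_v)^2+y_u^2+y_v^2$ shows
that $\sum_v(L_h)_{vv}z_v^2\le z^\top L_hz+y^\top Dy$. By
\eqref{eq:omega}, on the same subspace,
\[
 z^\top\Theta z=O(Bs^2)\,z^\top(L_\omega+\gamma I)z .
\]

Let $M$ be the block of $C^\top C$ on the vertices of the current graph.
We have shown that all but $p/\sqrt S$ of its eigenvalues are
$\Omega(1/(Bs^2))$. Since $\sum_ec_ec_e^\top\preceq I$,
\[
 \sum_e\|(I-C^\top C)^Kc_e\|^2\le\Tr(I-M)^{2K}
 \le p/\sqrt S+2p\,e^{-\Omega(s^8)}\le2p/\sqrt S .
\]
So at least $p/2-p/s-2p/S^{1/4}\ge p/4$ edges satisfy \eqref{eq:good}.

In both cases, each nonzero entry of $C$ is $\pm1$ or $\pm\sqrt{w_e}$
times a power of two with exponent $O(s)$ in absolute value.
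\end{proof}

\section{Sparsifying a graph}\label{sec:graph}

\begin{lemma}[One phase]\label{lem:phase}
Let $G$ have at most $n$ vertices and $p$ edges. Let
$\sqrt{n/p}\le\rho\le\rho_0$, where $\rho_0>0$ is a small constant.
Algorithm~\ref{alg:phase} returns $x\in[-1,1]^p$ with at least $2^{-13}p$
entries equal to $-1$. With high probability, every $f$ satisfies
\begin{equation}\label{eq:phase}
 \Bigl|\sum_ex_ew_e(\nabla_ef)^2\Bigr|=O(\rho)\,f^\top L_Gf .
\end{equation}
The expected time is $O(p\rho^{-2-\alpha}(\log\log n)^{O(1)})$.
\end{lemma}

Let $\Delta$ be the largest power of four that is at most $\rho^{-2}$. By
Lemma~\ref{lem:bands}(i), the matrix $C$ below has at most $c_0p/\Delta$
columns, for a constant $c_0\ge1$. Set $\delta=2^{12}c_0/\Delta$. For
small enough $\rho_0$ we have $1/n\le\delta\le1$.

\begin{algorithm}[htbp]
\caption{\textsc{Phase}$(G,\rho)$}\label{alg:phase}
\begin{enumerate}[leftmargin=2.4em,itemsep=2pt,topsep=3pt]
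\item Build $G^*$ by Lemma~\ref{lem:bands}. If at least half its edges are
loops, return $-1$ on the loops and $0$ elsewhere.
\item Apply Lemma~\ref{lem:poincare} to the other edges, and keep those
inside parts. Repeat this step if fewer than $p/4$ are kept.
\item Build $C$ for the kept edges by Lemma~\ref{lem:operator}. Let $u_e$
denote column $e$ of $U=I-(I-CC^\top)^K$, which is not formed explicitly.
\item Estimate $\|u_e\|^2$ and $\|(I-C^\top C)^Kc_e\|^2$ within a factor of
two. Let $E_0$ contain the edges with $\omega_e=w_e^*$ whose estimates are
at most $\delta/2$ and $2S^{-1/4}$, respectively.
\item Let $x$ be the output of
\textsc{PausedWalk}$((u_e)_{e\in E_0};\delta)$, extended by zero.
\item If $x$ or $-x$ has at least $2^{-13}p$ entries equal to $-1$, return
it. Otherwise start a new attempt at step 2.
\end{enumerate}
\end{algorithm}

\paragraph{Splitting the edge vectors.}
Let $\Pi$ project onto $\im C$, let $a_e$ be column $e$ of $\Pi$, and put
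$v_e=a_e-u_e$. We have $0\preceq U\preceq\Pi$. Hence, for each of the
families $(a_e)$, $(u_e)$, and $(v_e)$, the outer products sum to at most
$I$. The vector $v_e$ lies in $\im C$, and
$C^\top v_e=(I-C^\top C)^Kc_e$. Since $C^\top C\succeq\gamma'I$, correct
estimates in step 4 and \eqref{eq:S} imply that every $e\in E_0$ has
\begin{equation}\label{eq:split}
 \|u_e\|^2\le\delta,\qquad
 \|v_e\|^2\le4S^{-1/4}/\gamma'\le\delta/\log^3n .
\end{equation}
Now write
\[
 \sum_ex_ea_ea_e^\top
 =\sum_ex_eu_eu_e^\top+\sum_ex_ea_ev_e^\top+\sum_ex_ev_eu_e^\top .
\]
Theorem~\ref{thm:partial} bounds the first sum. It also says that $x$ is
dominated, so Lemma~\ref{lem:cross}, with $4\delta$ in place of $\delta$,
bounds the other two. With high probability the total has norm
$O(\sqrt\delta)=O(\rho)$.

\paragraph{Returning to the original graph.}
Given $f$, take $f^*$ from Lemma~\ref{lem:bands} and write $\mathcal E^*$
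for its energy in $G^*$. Part (iii) of that lemma and Cauchy--Schwarz give
\begin{equation}\label{eq:transfer}
 \sum_e\bigl|w_e(\nabla_ef)^2-w_e^*(\nabla_ef^*)^2\bigr|
 =O(\rho)\,f^\top L_Gf .
\end{equation}
In particular $\mathcal E^*=O(f^\top L_Gf)$. A loop has $\nabla_ef^*=0$,
so \eqref{eq:transfer} proves \eqref{eq:phase} for a return in step 1.

Otherwise shift $f^*$ on each part to get a function $\tilde f$ satisfying
\eqref{eq:poincare}, and put $y=C\Theta^{1/2}\tilde f$. Then
$\|y\|^2=\tilde f^\top(L_\omega+\Gamma)\tilde f\le2\mathcal E^*$. Since
$y\in\im C$, every $e\in E_0$ has
$\langle a_e,y\rangle=y_e=\sqrt{w_e^*}\,\nabla_ef^*$. Therefore
\[
 \Bigl|\sum_ex_ew_e^*(\nabla_ef^*)^2\Bigr|
 \le\Bigl\|\sum_ex_ea_ea_e^\top\Bigr\|\,\|y\|^2=O(\rho)\,\mathcal E^* .
\]
With \eqref{eq:transfer}, this proves \eqref{eq:phase} for both $x$ and
$-x$, with high probability in each attempt.

\paragraph{The number of attempts.}
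With probability at least $4/5$, at least $p/512$ edges satisfy
\eqref{eq:good}. Since $\sum_e\|u_e\|^2\le\Tr\Pi\le c_0p/\Delta$, at most
$p/1024$ edges have $\|u_e\|^2>\delta/4$. Correct estimates then give
$|E_0|\ge p/1024$. By Theorem~\ref{thm:partial}(i), with probability at
least $1/3$ at least $2^{-12}p$ entries of $x$ are $\pm1$, and step 6
returns. An attempt thus returns with probability at least $1/4$. The
expected number of attempts is constant, so with high probability none of
them violates \eqref{eq:phase}.

\paragraph{The cost of a phase.}
Steps 1--3 take expected time $p\Delta\Lambda^{O(1)}$. The quantities in
step 4 are squared row norms of $U$ and of $C(I-C^\top C)^K$. In the walk
we have $H(x)=U\diag(x)U$, and $\|Y_t^ku_e\|^2$ is the squared norm of row
$e$ of $UY_t^k$.

Each of these matrices is applied by $O(K\ell)$ products with $C$,
$C^\top$, or a diagonal matrix, and as many vector subtractions. The
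factors have $O(p)$ nonzero entries, at most $\Delta+1$ in any row or
column, and each entry has $O(s)$ bits. Exact evaluation on a sign vector
therefore uses $O(K\ell p)$ operations on numbers with $O(K\ell s)$ bits.
We have $K=Bs^{10}$ and $\ell,s=O(\Lambda)$. By Lemma~\ref{lem:packing},
one step of the walk costs $pB^3\Lambda^{O(1)}$. There are
$O(\Delta\ell^6)$ steps, so an attempt takes expected time
\[
 p\Delta B^3\Lambda^{O(1)}
 =O\bigl(p\Delta^{1+\alpha/2}(\log\log n)^{O(1)}\bigr).
\]
This completes the proof of Lemma~\ref{lem:phase}.

\paragraph{Proof of Theorem~\ref{thm:main}.}
Let $p_j$ be the number of edges before phase $j=0,1,\ldots$, and stop as
soon as $p_j\le C_1n/\eps^2$. In phase $j$, apply Lemma~\ref{lem:phase}
with
\begin{equation}\label{eq:schedule}
 \rho_j=\sqrt{n/p_j}+\frac{\eps}{C_1(j+1)^2}.
\end{equation}
Multiply each weight by $1+x_e$, round it with relative error at most
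$1/n$, and delete the edges of weight zero. Since $1/n\le\rho_j$, every
energy changes by a factor $1\pm O(\rho_j)$.

We have $p_{j+1}\le(1-2^{-13})p_j$, so there are $O(\log n)$ phases, and
with high probability all are accurate. The terms $\sqrt{n/p_j}$ grow at
least geometrically and stay below $\eps/\sqrt{C_1}$. Hence
$\sum_j\rho_j=O(\eps/\sqrt{C_1})$. For a large constant $C_1$, every
$\rho_j$ is at most $\rho_0$ and the factors multiply to within
$1\pm\eps$. Up to a factor $(\log\log n)^{O(1)}$, the expected time of the
phases is at most
\[
 \sum_{j\ge0}(1-2^{-13})^jm\left(\frac{C_1(j+1)^2}\eps\right)^{2+\alpha}
 =O(\eps^{-2-\alpha}m).
\]

\section{Maintaining the sparsifier}\label{sec:dynamic}

We prove Theorem~\ref{thm:dynamic}, with $\eps$ fixed and $\alpha=1$.
Under its hypotheses, Abraham et al.~\cite{ADKKP} maintain with high
probability a $(1\pm\eps/3)$-sparsifier $G_0$ with at most
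$p_0=n\log^{O(1)}n$ edges and polynomially bounded weights. Their expected
amortized update time is $\log^{O(1)}n$.

Put $p_j=(1-2^{-15})^jp_0$. Layer $j$ receives a changing graph $G_j$ with
at most $p_j$ edges and maintains a reweighted subgraph $G_{j+1}$ with at
most $p_{j+1}$ edges. A weight change counts as a deletion and an
insertion, and deletions are passed on first. After $O(\log\log n)$ layers
we have $p_j\le C_1n/\eps^2$ and stop.

\paragraph{Epochs.}
Each layer works in epochs of a fixed number of updates. If $G_j$ has
fewer than $p_j/2$ edges when an epoch starts, the layer copies its input.
Otherwise it runs Algorithm~\ref{alg:phase} with twice the tolerance in
\eqref{eq:schedule}. Then $\Delta$, $K$, $\ell$, and $T$ are all
$(\log\log n)^{O(1)}$. The layer saves the structures and the random bits
of the successful attempt, including a sign for every edge and every step
of the walk. It also saves the choice between $x$ and $-x$.

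An inserted edge gets $x_e=0$. A deletion makes some edges \emph{retire},
after which they also have $x_e=0$. The following rules preserve the two
global inequalities in our analysis.

\paragraph{Retiring edges.}
First, retire the deleted edge. If it belongs to $\calF$, also retire
every edge with an end in a block that it separates. There are at most two
such blocks in each of $O(\log n)$ bands, and binary search in the
preorder finds them. The paths used by the unretired edges are intact, so
Lemma~\ref{lem:bands}(iii) holds for these edges with the current
Laplacian. Nothing more is needed if the phase returned in step 1.

Second, discard each cell of Lemma~\ref{lem:poincare} that contains an end
of an edge retired by the first rule. Delete the sampled edges at these
cells from their expanders, and apply Fact~\ref{fact:sw}(b). Discard also
the cells that this prunes or isolates. Once an expander has lost more
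than a $\phi/10$ fraction of its edges, discard all its cells. Retire all
edges that meet a discarded cell; these retirements trigger no further
action. The surviving cells are intact, and those of each part form a
$\phi/6$-expander. If we divide $\gamma$ by $64$ from the start,
\eqref{eq:poincare} continues to hold over the unretired edges, for
functions set to zero on the discarded cells.

The two rules take amortized time $\log^{O(1)}n$ per deletion and retire
at most that many edges.

\paragraph{Recomputing the coloring.}
Replace the rows of retired edges in $C$ by zero. This preserves
$\gamma'I\preceq C^\top C\preceq I$. Let $x$ be the result of steps 4 and 5
on the new matrix, with retired edges excluded from $E_0$, using the saved
bits and the saved choice of sign. The updates reaching a layer depend
only on the adversary and the earlier layers. In each attempt, the retired
set at a given time is thus independent of the bits used in steps 4 and 5.
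The proofs of \eqref{eq:split} and \eqref{eq:phase} apply unchanged. A
union bound over attempts and times shows that, with high probability,
\eqref{eq:phase} always holds for the current graph.

Call two rows of $C$ adjacent if they initially share a nonzero column.
Each row has at most $2\Delta$ neighbors. Steps 4 and 5 consist of
$R=(\log\log n)^{O(1)}$ rounds of products by $C$ or $C^\top$ and of
coordinatewise operations. So $x_e$ depends only on the rows and saved
bits within distance $R$ of $e$. When an edge retires, we recompute the
entries within distance $R$ of it by simulating the algorithm on the ball
of radius $2R$. Since that ball has $(2\Delta)^{O(R)}$ rows, there is a
bound $Q=\exp((\log\log n)^{O(1)})$ such that $k$ updates take time at
most $kQ$ and change at most $kQ$ entries of $x$.

\paragraph{Proof of Theorem~\ref{thm:dynamic}.}
Give each epoch of layer $j$ length $\lfloor2^{-15}p_j/Q\rfloor$. A
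coloring starts with at least $2^{-14}p_j$ entries equal to $-1$ and keeps
at least $2^{-15}p_j$ of them. A copied graph stays below $3p_j/4$ edges.
In both cases $G_{j+1}$ has at most $p_{j+1}$ edges.

Starting an epoch changes $O(p_j)$ edges of $G_{j+1}$ and takes expected
time $p_j(\log\log n)^{O(1)}$, which we charge to the previous epoch. One
update to $G_j$ therefore causes $O(Q)$ updates to $G_{j+1}$, amortized.
Over all layers, the expected amortized time is
$Q^{O(\log\log n)}\log^{O(1)}n=\exp((\log\log n)^{O(1)})$. As in the proof
of Theorem~\ref{thm:main}, a large $C_1$ makes the errors of the layers
multiply to within $1\pm\eps/3$. Together with the error of $G_0$, this
gives a $(1\pm\eps)$-sparsifier.

\end{document}
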